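\documentclass[11pt,a4paper]{article}
\usepackage[fleqn]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
{\theoremstyle{remark}\newtheorem{rem}{Remark}[section]}
\def\Proof{\medskip\noindent{\it Proof --- \ }}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\snh}{\operatorname{snh}}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\A}{\mathfrak A}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hf}{\mathcal H_{\rm fin}}
\newcommand{\M}{\mathcal M}
\newcommand{\Mev}{\mathcal M^{\rm ev}}
\newcommand{\Rc}{\check R}
\newcommand{\Sx}{\mathsf S}
\newcommand{\E}{\mathbf E}
\newcommand{\K}{\mathbf K}
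\newcommand{\bF}{\mathbf F}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Form factors and dynamical correlation functions\\[4pt]
of the antiferromagnetic XYZ chain\\[8pt] from its kink $S$-matrix}

\vspace{20pt}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the infinite XYZ chain with couplings $J_z>J_x,J_y>0$. We prove that its space of states is the Fock space of kinks associated with an elliptic $S$-matrix, on which energy and momentum are additive. The proof starts from this Fock space and reconstructs the local spins and the Hamiltonian. It follows that every dynamical two-point function in the ground state is the sum of a convergent form factor series, and that the form factors are given by traces of vertex operators. We compute the two-kink form factor of $\sigma^z$ in closed form and deduce the long-distance behavior of the longitudinal correlation function, including its amplitude.
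\end{abstract}

\section{Introduction}

The usual road from the exact solution of an integrable model to its dynamical properties is the form factor expansion: one inserts a basis of eigenstates between two local operators and sums the matrix elements \cite{Smi,JM}. For an infinite interacting chain, this requires a description of the Hilbert space built on the true ground state, a proof that the multi-particle states span it, and control of their form factors.

The algebraic Bethe Ansatz gives determinant formulas for the form factors of the finite XXZ chain \cite{KMT}. Their large-volume limit in the massive regime was analyzed in \cite{DGKS}, under hypotheses on the Bethe roots. The completely anisotropic XYZ chain \cite{Bax,JKM} is much harder, since no component of the total spin is conserved. Levy-Bencheton and Terras \cite{LBT} singled out its correlation functions as the main challenge for this approach, and took a first step by computing the form factors of the related cyclic solid-on-solid model. Scalar products for the eight-vertex model itself were later obtained at rational anisotropy \cite{SZZ}. These results concern finite chains, and do not control the sum over excited states in the thermodynamic limit.

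The vertex operator approach \cite{DFJMN,JM} works directly in infinite volume. It was extended to the XYZ chain in \cite{JMN,FIJKMY1,FIJKMY2,JKOS}, and free field formulas for correlation functions and form factors were found in \cite{LP,Las}; see also \cite{LT}. This approach assumes that the space of states of the chain is the one on which the vertex operators act, and that the multi-kink states form a basis of it (see \cite[Section 1.5.3]{DA} for a recent discussion of the first assumption). In the elliptic case one also lacks the quantum affine algebra which, for XXZ, provides a positive scalar product. To our knowledge, the form factor expansion of the XYZ chain has remained conjectural away from the free fermion lines.

In this article we prove it for all couplings $J_z>J_x,J_y>0$. We proceed in the direction opposite to the usual one. We start from the Fock space of kinks with Zamolodchikov's elliptic $S$-matrix \cite{Zam}, where completeness holds by construction, and we show that this space carries a spin chain, which turns out to be the XYZ chain.

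The starting point is borrowed from the operator-algebraic approach to integrable field theory: wedge-local fields \cite{Sch,BL,Lec,LS}, and endomorphisms defined by inner functions \cite{LW,BT}. The algebraic objects which emerge are those of the Kyoto school. In particular, the normal ordering relations of Section~\ref{sec-half} are of the type proposed in \cite{FIJKMY2}. Three steps are new:
\begin{itemize}
\item an exclusion estimate, which shows that the algebra of half-chain fields is of type I and produces the corner transfer matrix space with a positive scalar product;
\item a proof that a translation by one site removes exactly one spin $1/2$ from this space;
\item the identification of the couplings from the two lowest levels of this space.
\end{itemize}
No Bethe equations or free fields are used. The external inputs are the basic properties of Baxter's $R$-matrix, Tomita--Takesaki theory, and general facts on quantum spin systems \cite{BR}.

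The paper is organized as follows. In Section~\ref{sec-model} we define the Fock space and state the main theorem. In Section~\ref{sec-half} we construct the space of states of a half-chain. In Section~\ref{sec-inv} we reconstruct the local spins and the Hamiltonian. Section~\ref{sec-ff} is devoted to form factors, and Section~\ref{sec-as} to the long-distance behavior of the two-point function. Three appendices contain the properties of the $R$-matrix, the exclusion estimate, and the comparison with periodic chains.

\section{The XYZ chain and the Fock space of kinks}\label{sec-model}

Let $\A$ be the $C^*$-algebra generated by the Pauli matrices $\sigma_j^a$, $j\in\mathbb Z$, and $\A_I$ the subalgebra of the sites $j\in I$. We study the Hamiltonian $\sum_j\sum_aJ_a\sigma_j^a\sigma_{j+1}^a$ with $J_z>J_x,J_y>0$. Conjugation by $\sigma^y$ on every second site multiplies $\sigma_j^x$ and $\sigma_j^z$ by $(-1)^j$, and turns it into
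\begin{equation}\label{H}
H=\sum_jh_j,\qquad h_j=-J_x\sigma_j^x\sigma_{j+1}^x+J_y\sigma_j^y\sigma_{j+1}^y-J_z\sigma_j^z\sigma_{j+1}^z .
\end{equation}
We work with \eqref{H} throughout. We write $A(t)$ for the time evolution of $A\in\A$, and $\Theta$ for the spin flip, which fixes all $\sigma_j^x$ and changes the sign of all $\sigma_j^y,\sigma_j^z$. After a choice of the unit of energy, the couplings are (Appendix~\ref{app-R})
\begin{equation}\label{J}
J_x=\sum_{m\ \rm odd}\frac{x^m+y^m}{1+x^my^m},\quad
J_y=\sum_{m\ \rm odd}\frac{x^m-y^m}{1-x^my^m},\quad
J_z=\frac12+\sum_{m\ \rm even}\frac{x^m+y^m}{1+x^my^m},
\end{equation}
with $m\geq1$ and $|y|<x<1$. We set $x=e^{-\lambda}$. The XXZ chain corresponds to $y=0$.

For a real parameter $q$ with $|q|<x$, let
\begin{equation}
u_m=\frac{x^m-q^{2m}x^{-m}}{1-q^{2m}},\qquad v_m=\frac{q^m(x^m-x^{-m})}{1-q^{2m}},\qquad
k_m=\frac{x^{2m}-q^{2m}}{(1-q^{2m})(1+x^{2m})},
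\end{equation}
\begin{equation}\label{gamma}
\gamma_0(w)=\exp\sum_{m\geq1}\frac{u_mw^m-k_mw^{2m}}m,\qquad
\gamma_1(w)=\exp\sum_{m\geq1}\frac{v_mw^m-k_mw^{2m}}m ,
\end{equation}
and $r_s(\theta)=e^{is\theta}\gamma_s(e^{-i\theta})/\gamma_s(e^{i\theta})$ for $s=0,1$. Baxter's $R$-matrix is
\begin{equation}\label{R}
\Rc(\theta;q)=\begin{pmatrix}c&0&0&b\\0&a&d&0\\0&d&a&0\\b&0&0&c\end{pmatrix},\qquad
\begin{aligned}c+b&=r_0(\theta),&c-b&=r_0(\theta+\pi),\\a+d&=r_1(\theta),&a-d&=-r_1(\theta+\pi).\end{aligned}
\end{equation}
The value $q=y$ gives the $S$-matrix of the kinks, and is understood unless otherwise stated. The value $q=-xy$ gives the $R$-matrix of the lattice.

Functions of a rapidity $\theta\in\mathbb R/2\pi\mathbb Z$ are identified with functions of $\xi=e^{i\theta}$. With $(z;p)=\prod_{n\geq0}(1-zp^n)$, we set
\begin{equation}
\tau=\frac{\tau_-}{\tau_+},\qquad\tau_+(\xi)=\frac{(-x\xi^2;x^4)}{(-x^3\xi^2;x^4)},\qquad\tau_-(\xi)=\xi\,\tau_+(1/\xi).
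\end{equation}
Then $\tau(-\xi)=-\tau(\xi)$ and $\tau(x\xi)=\tau(1/\xi)=1/\tau(\xi)$. On the annulus $x\leq|\xi|\leq1$, that is, for $0\leq\Im\theta\leq\lambda$, the function $\tau$ is holomorphic, has modulus one on the boundary, and vanishes only at $\xi^2=-x$. On the middle circle it is the ratio of Jacobi functions $\vartheta_2/\vartheta_3$ of nome $x^2$. Its modulus has there non-degenerate maxima at $\xi=\pm\sqrt x$, of value
\begin{equation}
\kappa=\tau(\xi=\sqrt x)=2\sqrt x\,\frac{(-x^4;x^4)^2}{(-x^2;x^4)^2}<1 .
\end{equation}
The momentum and the energy of a kink are defined by
\begin{equation}\label{disp}
e^{ip(\theta)}=\tau(\theta),\qquad\eps(\theta)=p'(\theta)=\sum_{l\in\mathbb Z}\frac{(-1)^le^{2il\theta}}{\cosh l\lambda}>0 .
\end{equation}

Let $\mathfrak h=L^2(d\theta/2\pi)$ and $e_m=e^{im\theta}$. To $F\in\mathfrak h^{\otimes n}$ we associate the $(\mathbb C^2)^{\otimes n}$-valued function $\bF$ whose components are the parts of $F$ with given parities $\pm$ under the shifts $\theta_j\to\theta_j+\pi$. The operators
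\begin{equation}\label{S}
(\Sx_j\bF)(\dots,\theta_j,\theta_{j+1},\dots)=-\Rc_{j,j+1}(\theta_{j+1}-\theta_j)\,\bF(\dots,\theta_{j+1},\theta_j,\dots)
\end{equation}
define a unitary representation of the symmetric group on $\mathfrak h^{\otimes n}$. If $n=2$ and $F(\theta_1+\pi,\theta_2+\pi)=(-1)^sF(\theta_1,\theta_2)$, formula \eqref{S} reads
\begin{equation}\label{S2}
(\Sx_1F)(\theta_1,\theta_2)=-r_s(\theta_2-\theta_1)\,F(\theta_2,\theta_1).
\end{equation}
Let $\Pi_n$ be the projection on the space $\F_n$ of invariant functions. The Fock space is $\F=\bigoplus_{n\geq0}\F_n=\F^{\rm ev}\oplus\F^{\rm odd}$, with vacuum $\Omega$ and number operator $N$. On $\F_n$ we define
\begin{equation}
T=\prod_j\tau(\theta_j),\qquad\E=\sum_j\eps(\theta_j),\qquad\K=-i\sum_j\partial_{\theta_j}.
\end{equation}

\begin{thm}\label{main}
Let the couplings be given by \eqref{J} with $|y|<x<1$. There is a representation of $\A$ on $\F$, preserving $\F^{\rm ev}$ and $\F^{\rm odd}$, with the following properties.
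\begin{enumerate}
\item[(i)] $T\sigma_j^aT^{-1}=\sigma^a_{j+1}$, and $e^{it\E}Ae^{-it\E}=A(t)$ for all $A\in\A$.
\item[(ii)] $\omega=\langle\Omega,\cdot\,\Omega\rangle$ is a pure ground state of $H$, and $\F^{\rm ev}$ is its GNS space. The space $\F^{\rm odd}$ is the GNS space of the state obtained from $\omega$ by flipping the spins at sites $j\leq0$.
\item[(iii)] The translation invariant ground states of $H$ are the mixtures of the two distinct states $\omega$ and $\omega\circ\Theta$. The zero-temperature states of the periodic chains of even length converge to $\frac12(\omega+\omega\circ\Theta)$.
\end{enumerate}
\end{thm}

Parts (i) and (ii) are proved in Section~\ref{sec-inv}, and part (iii) in Appendix~\ref{app-gs}.

\section{Half-chain fields and their space of states}\label{sec-half}

For $\Psi\in\F_n$ let $Z^\dagger(f)\Psi=\sqrt{n+1}\,\Pi_{n+1}(f\otimes\Psi)$ and $\tilde Z^\dagger(f)\Psi=\sqrt{n+1}\,\Pi_{n+1}(\Psi\otimes f)$. Denote their adjoints by $Z(f)$ and $\tilde Z(f)$, and write $Z_m=Z(e_m)$, and so on. We introduce
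\begin{equation}
\psi_m=Z_m^\dagger+x^mZ_{-m},\qquad\tilde\psi_m=\tilde Z_m^\dagger+x^{-m}\tilde Z_{-m}.
\end{equation}
They raise $\K$ by $m$, and $\psi_m^*=x^m\psi_{-m}$, $\tilde\psi_m^*=x^{-m}\tilde\psi_{-m}$.

Let $\mathcal O$ be the algebra of functions holomorphic near $x\leq|\xi|\leq1$. For $f=\sum f_me_m\in\mathcal O$ we set $\psi[f]=\sum f_m\psi_m$. Then $\|\psi[f]\Psi\|\leq2\sup|f|\,\|(N+1)^{1/2}\Psi\|$, and $\psi[f]^*=\psi[f^\sharp]$ with $f^\sharp(\xi)=\overline{f(x/\bar\xi)}$. The annihilation part of $\psi[f]$ integrates the first variable against $f(\theta+i\lambda)$. Since $\tau(\theta+i\lambda)=\overline{\tau(\theta)}$ for real $\theta$, we have
\begin{equation}\label{Tpsi}
T\,\psi[f]\,T^{-1}=\psi[\tau f],\qquad\tau^\sharp=\tau .
\end{equation}
The next two lemmas are periodic versions of results of \cite{BL,LS}.

\begin{lemma}
$[\psi_m,\tilde\psi_k]=0$ on vectors with finitely many kinks.
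\end{lemma}

\Proof The creation parts commute, and so do the annihilation parts. On $\F_n\otimes\mathfrak h$ one has $(n+1)\Pi_{n+1}=1+\sum_j\Sx_j\Sx_{j+1}\cdots\Sx_n$, and only the term $j=1$ survives in the commutator with $Z_{-m}$. Thus, for $\Psi\in\F_n$,
\[
[Z_{-m},\tilde Z_k^\dagger]\Psi=\bra{e_{-m}}_1\Sx_1\cdots\Sx_n(\Psi\otimes e_k),\qquad
[\tilde Z_{-k},Z_m^\dagger]\Psi=\bra{e_{-k}}_{n+1}\Sx_n\cdots\Sx_1(e_m\otimes\Psi).
\]
Both operators multiply $\mathbf\Psi(\theta_1,\dots,\theta_n)$ by a matrix $(-1)^n\int e^{i(m+k)\beta}L(\beta)\,d\beta/2\pi$. The entries of $L$ are, respectively,
\[
L_1=\sum_\eta\prod_{j=1}^n\Rc^{\eta_{j-1}b_j}_{a_j\eta_j}(\theta_j-\beta),\qquad
L_2=\sum_\eta\prod_{j=1}^n\Rc^{b_j\eta_j}_{\eta_{j-1}a_j}(\beta-\theta_j),
\]
with $\eta_0=(-1)^m$ and $\eta_n=(-1)^k$. The function $L_2$ is holomorphic for $0\leq\Im\beta\leq\lambda$, and $L_2(\beta+i\lambda)=L_1(\beta)$ by the crossing relation \eqref{cross}. Shifting the contour gives $x^{-k}[\tilde Z_{-k},Z_m^\dagger]=x^m[Z_{-m},\tilde Z_k^\dagger]$, which is the claim. \qed

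\medskip
Vectors with finitely many kinks are entire vectors for all these fields. Hence $\psi[f]$ is essentially self-adjoint if $f=f^\sharp$. Let $\M$ be the von Neumann algebra generated by the operators $e^{i\psi[f]}$ with $f=f^\sharp\in\mathcal O$; Laurent polynomials $f$ suffice, by approximation. The exponentials of the symmetric combinations of the $\tilde\psi_k$ belong to the commutant $\M'$.

The algebra $\M$ is invariant under $\Ad e^{i\alpha\K}$ and under $\iota=\Ad(-1)^N$. Let $\Mev$ be its $\iota$-invariant part. We say that $A\in\M$ has \emph{degree} $d$ if it raises $\K$ by $d$, and we write $\omega(A)=\langle\Omega,A\Omega\rangle$.

\begin{lemma}\label{lem-mod}
$\Omega$ is cyclic and separating for $\M$, with modular operator $\Delta=x^{2\K}$. In particular,
\begin{equation}\label{kms}
\omega(AA^*)=x^{2d}\,\omega(A^*A)\qquad\text{if $A\in\M$ has degree $d$.}
\end{equation}
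\end{lemma}

\Proof Let $X=\psi_{m_1}\cdots\psi_{m_n}$ and $\tilde X=\tilde\psi_{m_n}\cdots\tilde\psi_{m_1}$. Since $\psi_m\Omega=\tilde\psi_m\Omega$, we have $X\Omega=\tilde X\Omega$. The top component of this vector is $\sqrt{n!}\,\Pi_n(e_{m_1}\otimes\cdots\otimes e_{m_n})$. These vectors are therefore total, and $\Omega$ is cyclic for $\M$ and for $\M'$.

The fields $\psi_m$ commute with $\M'$ and the $\tilde\psi_m$ with $\M$. So the Tomita operator maps $X\Omega$ to $X^*\Omega$, and its adjoint maps $\tilde X\Omega$ to $\tilde X^*\Omega$. With $d=\sum m_j$ we have $X^*\Omega=x^d\tilde\psi_{-m_1}\cdots\tilde\psi_{-m_n}\Omega$, whence $\Delta X\Omega=x^{2d}X\Omega$. \qed

\begin{lemma}\label{lem-no}
Write $\gamma_s(w)=\sum_{l\geq0}\gamma_{s,l}w^l$. For $m+n\equiv s\bmod2$ we have, on the domain of $N$,
\begin{equation}\label{no}
\sum_{l\geq0}\gamma_{s,l}\big(\psi_{m+l}\psi_{n-l}+\psi_{n-s+l}\psi_{m+s-l}\big)=\gamma_0(x)\,(x^m+x^{-m})\,\delta_{m+n,0}.
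\end{equation}
\end{lemma}

\Proof The series converges because $\gamma_s$ has radius of convergence larger than $1/x$. Apply it to $\Omega$. The two-kink component is $\sqrt2\,\Pi_2g$, where
\[
g=\gamma_s(e^{i(\theta_1-\theta_2)})\,(e_m\otimes e_n+e_{n-s}\otimes e_{m+s}).
\]
It vanishes, since $\Sx_1g=-g$ by \eqref{S2}. The vacuum component is the right-hand side of \eqref{no}, since $\langle\Omega,\psi_j\psi_k\Omega\rangle=x^j\delta_{j+k,0}$. The identity extends to all vectors $\tilde X\Omega$ by commutation, and these span a core for $N$. \qed

\medskip
The main analytic input is the following exclusion estimate. It is proved in Appendix~\ref{app-ex}.

\begin{prop}\label{prop-ex}
There is $\nu>0$ such that, for every $A\in\M$ of degree $d$ with $\|A\|\leq1$, the $n$-kink component of $A\Omega$ satisfies $\|(A\Omega)_n\|\leq C_d\,e^{-\nu n}$. This component lies in a compact set which depends only on $n$ and $d$.
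\end{prop}

\begin{prop}\label{prop-H}
There is a closed subspace $\HH\subset\F$, invariant under $\M$ and $e^{i\alpha\K}$, with the following properties. Let $\varpi$ be the representation of $\M$ on $\HH$, and $D$ the restriction of $\K$ shifted by a suitable constant.
\begin{enumerate}
\item[(i)] $D$ has non-negative integer spectrum. Its kernel is spanned by a unit vector $\ket0$, with $\psi_0\ket0=\mathsf c\ket0$ and $\mathsf c=\gamma_0(x)^{1/2}$. The eigenspace $\HH_d$ is spanned by the vectors $\psi_{m_1}\cdots\psi_{m_k}\ket0$ with $m_1>\dots>m_k\geq1$ and $\sum m_j=d$.
\item[(ii)] $\varpi\oplus(\varpi\circ\iota)$ is an isomorphism of $\M$ onto $B(\HH)\oplus B(\HH)$. Thus $\varpi$ identifies $\Mev$ with $B(\HH)$.
\item[(iii)] $\omega(A)=\tr\big(x^{2D}\varpi(A)\big)/\tr x^{2D}$ for $A\in\Mev$.
\end{enumerate}
\end{prop}

\Proof \emph{Minimal projections.} Let $\M_0$ be the algebra of elements of degree zero. By Proposition~\ref{prop-ex}, the image of its unit ball under $A\mapsto A\Omega$ is relatively compact. Suppose that a non-zero projection of $\M_0$ dominated no minimal one. We could then halve it indefinitely into projections of equal $\omega$-weight. The associated Rademacher operators would give infinitely many orthogonal vectors $A\Omega$ of equal norm, which is impossible. So $1$ is a sum of minimal projections of $\M_0$.

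Let $P$ be one of them. If $u\in P\M P$ has degree $d$, then $u^*u=uu^*=\|u\|^2P$, and \eqref{kms} forces $u=0$ or $d=0$. Hence $P\M P=\mathbb CP$, and $\M$ acts irreducibly on $\HH=\overline{\M P\Omega}$. Moreover, $\M$ is a direct sum of algebras $B(\HH)$ of this kind.

\emph{The grading.} Choose a maximal family of elements $u_i\in\M P$, of degrees $d_i$, with $u_i^*u_j=\delta_{ij}P$. The projections $u_iu_i^*$ are orthogonal, so \eqref{kms} gives $\omega(P)\sum_ix^{2d_i}\leq1$. Hence $\K$ is bounded below on $\HH$, and its eigenspaces are finite-dimensional and spanned by the $u_i\Omega$. This defines $D$, the spaces $\HH_d$, and their algebraic sum $\Hf$.

By Proposition~\ref{prop-ex}, the vectors of $\Hf$ lie in the domain of all powers of $N$ and are entire for the fields. Thus $\psi_m$ maps $\HH_d$ to $\HH_{d+m}$, and \eqref{no} holds on $\Hf$. Let $\ket0\in\HH_0$ be a unit eigenvector of $\psi_0$. The case $m=n=0$ of \eqref{no} shows that its eigenvalue is $\pm\mathsf c$. The closed span of the monomials in the $\psi_m$ applied to $\ket0$ is $\M$-invariant, so these vectors span $\Hf$.

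\emph{Ordering.} If $m\leq n$, relation \eqref{no} expresses $\psi_m\psi_n$ through a scalar and products $\psi_{m+l}\psi_{n-l}$ with $l\geq1$. In a monomial applied to $\ket0$, this operation shortens the monomial or lowers the level of one intermediate vector. Since levels are non-negative, the process ends with ordered monomials. This proves (i) up to the sign of $\mathsf c$.

The same process shows that this sign determines all expectation values in $\ket0$, and hence the representation. An equivalence of representations preserves $D$, so opposite signs give inequivalent representations. Since $\iota$ changes the sign, both signs occur, and (ii) follows. Finally, \eqref{kms} applied to rank one operators gives (iii). \qed

\medskip
We shall need the vector $\ket1=\psi_1\ket0$. Relation \eqref{no} for $(m,n)=(-1,1)$ and $(0,1)$ gives
\begin{equation}\label{level1}
\psi_{-1}\ket1=\mathsf c^2\mathsf n\,\ket0,\qquad\psi_0\ket1=-\mathsf c\,v_1\ket1,\qquad
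\mathsf n=x+x^{-1}-u_1=\frac{1-x^2y^2}{x(1-y^2)} .
\end{equation}
In particular $\ket1\neq0$.

\section{Solution of the quantum inverse problem}\label{sec-inv}

\subsection{Reconstruction of the local spins}

By \eqref{Tpsi}, $\rho=\Ad T$ maps $\M$ into itself. It commutes with $\iota$. We decompose the representation $\varpi\circ\rho$ by means of the following lemma.

\begin{lemma}\label{lem-un}
Let $k\in\{1,2\}$, and let $P=\xi^k(P_0+P_1\xi^{-1}+\cdots)$ and $Q=Q_0+Q_1\xi+\cdots$ be formal series with $P_0Q_0\neq0$. Let $Y$ be a sesquilinear form on $\Hf$ such that
\begin{equation}\label{Yrel}
Y\,\psi[Pe_m]=c_m\,\psi[Qe_m]\,Y\qquad(m\in\mathbb Z)
\end{equation}
with non-zero constants $c_m$. If $\bra0Y\ket j=0$ for $0\leq j<k$, then $Y=0$.
\end{lemma}

\Proof Each matrix element of \eqref{Yrel} is a finite sum. We first show that $\bra0Y=0$, by induction on the level. An ordered monomial of level at least $k$ has the form $\psi_{m+k}w$ with $m\geq0$. By \eqref{Yrel}, $\bra0Y\psi_{m+k}\ket w$ is a combination of values of $\bra0Y$ on lower levels, so it vanishes. Next, for $m<0$, \eqref{Yrel} expresses $\bra w\psi_mY$ through $\bra wY$ and bras of level lower than that of $\bra w\psi_m$. A second induction gives $Y=0$. \qed

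\begin{prop}\label{prop-V}
There is an isometry $V$ of $\HH$ with $\bra0V\ket0>0$ such that $V_+=V$ and $V_-=(-1)^DV(-1)^D$ satisfy
\begin{equation}\label{cuntz}
V_a^*V_b=\delta_{ab},\qquad\sum_{a=\pm}V_aV_a^*=1,\qquad
\varpi(\rho(A))=V_+\varpi(A)V_+^*+V_-\varpi(\iota(A))V_-^* .
\end{equation}
Moreover $x^DV=V^*x^D$.
\end{prop}

\Proof By Proposition~\ref{prop-H}, $\varpi\circ\rho$ is a direct sum of copies of $\varpi$ and $\varpi\circ\iota$. Each copy is given by an isometry $V$ with $\psi[\tau f]V=\pm V\psi[f]$ for all $f\in\mathcal O$, as forms on $\Hf$. Taking adjoints and $f=\tau_+e_m$, we get for $W=V^*$
\begin{equation}\label{Wrel}
W\,\psi[\tau_-e_m]=\pm\,\psi[\tau_+e_m]\,W .
\end{equation}
By Lemma~\ref{lem-un} with $k=1$, there is at most one copy for each sign, and $\bra0V\ket0\neq0$. Since $\tau$ is odd, conjugation by $(-1)^D$ reverses the sign. So there is exactly one copy of each kind, which is \eqref{cuntz}.

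Now take the sign $+$ and $f=\tau_-(\xi/x)e_m$. Since $\tau(\xi)\tau(\xi/x)=1$, we obtain
\[
V\psi[\tau_-(\xi/x)e_m]=\psi[\tau_+(\xi/x)e_m]V .
\]
This says that the form $x^DVx^{-D}$ satisfies \eqref{Wrel}. It has the same vacuum matrix element as $W$, so it equals $W$ by Lemma~\ref{lem-un}. \qed

\medskip
The $V_\pm$ are the type I vertex operators of \cite{JMN}. We define the local spins as the elements of $\Mev\simeq B(\HH)$ given by
\begin{equation}\label{spins}
\sigma_1^x=V_+V_+^*-V_-V_-^*,\qquad\sigma_1^z=V_+V_-^*+V_-V_+^*,\qquad\sigma^y_1=i\sigma_1^x\sigma_1^z,
\end{equation}
and we set $\sigma_j^a=T^{j-1}\sigma_1^aT^{1-j}$ for all $j\in\mathbb Z$. The $\sigma_1^a$ are Pauli matrices which commute with $\rho(\Mev)$. We thus obtain a representation of $\A$ on $\F$, in which $T$ is the translation. The products $V_{a_1}\cdots V_{a_n}$ play the role of the $\sigma^x$ basis for the sites $1,\dots,n$, and the commutant of $\A_{[1,n]}$ in $\Mev$ is $\rho^n(\Mev)$.

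Let $U$ be the central element of $\M$ with $\varpi(U)=1$ and $\iota(U)=-U$. By \eqref{cuntz},
\begin{equation}\label{U}
\rho^n(U)=U\sigma_1^x\cdots\sigma_n^x .
\end{equation}
Hence an element of $\A_{[1,n]}$ commutes with the odd elements of $\rho^n(\M)$ if it is even under $\Theta$, and anticommutes with them if it is odd. Translating \eqref{U}, we also see that $\Ad U$ flips the spins at sites $j\leq0$ and fixes the others.

Let $T_{1/2}$ be the multiplication by $\prod_j\tau(\theta_j+i\lambda/2)$. Its norm on $\F_n$ is at most $\kappa^n$. A vector $\Psi$ in the domain of $\Delta^{1/2}=x^\K$ is holomorphic under a common shift of all rapidities into the strip $0<\Im\theta<\lambda$. Therefore
\begin{equation}\label{half}
\Delta^{1/4}T^r\Psi=T_{1/2}^r\,\Delta^{1/4}\Psi,\qquad r\geq0 .
\end{equation}
We recall that $\|\Delta^{1/4}A\Omega\|\leq\|A\|$ for $A\in\M$. If $A\in\rho^r(\M)$, \eqref{half} thus gives $\|\Delta^{1/4}(A-\omega(A))\Omega\|\leq\kappa^r\|A\|$. So $\bigcap_r\rho^r(\M)=\mathbb C$, and
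\begin{equation}\label{gen}
\text{the spins at sites $j\geq1$ generate }\Mev .
\end{equation}

\subsection{Identification of the Hamiltonian}

Let $T(\alpha)=e^{i\alpha\K}Te^{-i\alpha\K}=\prod_j\tau(\theta_j+\alpha)$. The endomorphism $\rho_\alpha=\Ad T(\alpha)$ is described by \eqref{cuntz} with $V_a(\alpha)=e^{i\alpha D}V_ae^{-i\alpha D}$. Note that $V_-(\alpha)=V(\alpha+\pi)$.

The $T(\alpha)$ commute. So the two families $V_a(\alpha)V_b(\beta)$ and $V_a(\beta)V_b(\alpha)$ decompose the same representation $\varpi\circ\rho_\alpha\circ\rho_\beta$ into irreducible ones, and there is a unitary matrix $R$ with
\begin{equation}\label{exch}
V_a(\alpha)V_b(\beta)=\sum_{c,d}V_c(\beta)V_d(\alpha)\,R^{cd}_{ab}(\alpha-\beta),\qquad R(0)=1 .
\end{equation}
It satisfies the Yang--Baxter equation \eqref{ybe}, because triple products of the $V$'s are linearly independent. It preserves the product $ab$, which labels the type of the representation. It is invariant under reversal of all indices, by conjugation with $(-1)^D$. Hence it commutes with $\sigma^x\otimes\sigma^x$ and $\sigma^z\otimes\sigma^z$.

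Write $[X]_s=\frac12\big(X+(-1)^s(-1)^DX(-1)^D\big)$. Then \eqref{exch} is equivalent to
\begin{equation}\label{exch2}
[V(\alpha)V(\beta)]_s=R_s(\alpha-\beta)\,[V(\beta)V(\alpha)]_s,\qquad s=0,1,
\end{equation}
with scalar functions $R_s$. As in \eqref{R}, the eigenvalues of $R(\alpha)$ for $\sigma^z\otimes\sigma^z=(-1)^s$ are $R_s(\alpha)$ if $\sigma^x\otimes\sigma^x=1$, and $(-1)^sR_s(\alpha+\pi)$ if $\sigma^x\otimes\sigma^x=-1$.

\begin{lemma}\label{lem-G}
The functions $G_s(\zeta)=\bra0V\zeta^DV\ket s$, $s=0,1$, are holomorphic for $|\zeta|<1/x$ and have no zero for $|\zeta|\leq1$. One has
\begin{equation}\label{RG}
R_s(\alpha)=e^{is\alpha}\frac{G_s(e^{-i\alpha})}{G_s(e^{i\alpha})},\qquad
\frac{G_0'(0)}{G_0(0)}=\frac{x(1-y^2)}{1-x^2y^2},\qquad\frac{G_1'(0)}{G_1(0)}=\frac{y(1-x^2)}{1-x^2y^2}.
\end{equation}
\end{lemma}

\Proof Let $W=V^*$. Since $x^DV=Wx^D$, we have $G_s(\zeta)=\bra0W(x\zeta)^DV\ket s$, which gives the holomorphy. We also have $G_s(\zeta)=x^s\bra0W\zeta^DW\ket s$.

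Write $W\ket j=W_{0j}\ket0+W_{1j}\ket1+\cdots$. Apply \eqref{Wrel} with $m=0$ and $m=-1$ to $\ket0$. As $\tau_+$ and $\tau_-/\xi$ are even, \eqref{level1} gives
\[
W_{01}=\mathsf c\,W_{00},\qquad W_{10}=\frac{W_{00}}{\mathsf c\,\mathsf n},\qquad W_{11}=-\frac{v_1W_{00}}{\mathsf n}.
\]
So $G_s(0)\neq0$, and the two logarithmic derivatives at $0$ are $W_{01}W_{10}/W_{00}^2=1/\mathsf n$ and $W_{11}/W_{00}=-v_1/\mathsf n$, as claimed.

For $|\zeta|=1$, the operator $Y=W\zeta^DW$ comes from an intertwiner of $\rho\circ\rho_\alpha$, with $\zeta=e^{i\alpha}$. As for \eqref{Wrel}, it satisfies
\[
Y\,\psi[\tau_-(\xi)\tau_-(\xi/\zeta)e_m]=\zeta^m\,\psi[\tau_+(\xi)\tau_+(\zeta\xi)e_m]\,Y .
\]
Matrix elements of this relation are finite sums, so it extends analytically to $0<|\zeta|\leq1$. It holds separately for $[Y]_0$ and $[Y]_1$. If $G_s(\zeta)=0$ at such a point, Lemma~\ref{lem-un} with $k=2$ gives $[Y]_s=0$, that is,
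\[
V_+\zeta^DV_++(-1)^sV_-\zeta^DV_-=0 .
\]
Multiplying on the left by $V_+^*$ gives $\zeta^DV=0$, which is absurd. The formula for $R_s$ is the matrix element of \eqref{exch2} between $\bra0$ and $\ket s$. \qed

\begin{prop}\label{prop-R}
$R(\alpha)$ is a scalar multiple of $\Rc(\alpha;-xy)$. In particular, $-iR'(0)$ is the Hamiltonian density of \eqref{H}--\eqref{J}, up to an additive constant.
\end{prop}

\Proof Write $R=\exp i\big(\varphi+\sum_a\vartheta_a\,\sigma^a\otimes\sigma^a\big)$, with smooth real functions vanishing at $0$. Set $\mathsf h=-iR'(0)$ and $\mathsf h_a=\vartheta_a'(0)$. Differentiating the Yang--Baxter equation gives Sutherland's relation \cite{Sut},
\[
R_{23}^{-1}R_{23}'-R_{12}'R_{12}^{-1}=iR_{12}\mathsf h_{23}R_{12}^{-1}-iR_{23}^{-1}\mathsf h_{12}R_{23}.
\]
The coefficients of $\sigma_2^a\sigma_3^a$ yield
\begin{equation}\label{ode}
\vartheta_x'=\mathsf h_x\cos2\vartheta_y\cos2\vartheta_z\qquad\text{and its cyclic permutations.}
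\end{equation}
Hence $\sin2\vartheta_a=\mathsf h_a\,\mathsf s(\alpha)$, with the same function $\mathsf s$ for $a=x,y,z$.

Write $\log\big(G_s(\zeta)/G_s(0)\big)=\sum_mg_{s,m}\zeta^m$. The form of the eigenvalues of $R$ and Lemma~\ref{lem-G} give
\begin{equation}\label{angles}
\vartheta_x-\vartheta_y=-2\sum_{m\ \rm odd}g_{0,m}\sin m\alpha,\qquad
\vartheta_x+\vartheta_y=-2\sum_{m\ \rm odd}g_{1,m}\sin m\alpha,\qquad\vartheta_z(\pi)=-\frac\pi2 .
\end{equation}
The last equality follows from the winding number of
\[
e^{4i\vartheta_z}=-\frac{R_0(\alpha)R_0(\alpha+\pi)}{R_1(\alpha)R_1(\alpha+\pi)} .
\]

At some point $2\vartheta_z=-\pi/2$, so $|\mathsf h_z|\geq|\mathsf h_x|,|\mathsf h_y|$. Equality would make this point a stationary point of \eqref{ode}, which cannot be reached in finite time. Therefore $\cos2\vartheta_x$ and $\cos2\vartheta_y$ stay positive, $\vartheta_z$ is strictly decreasing, $\mathsf h_z<0$, and $\mathsf s>0$ on $(0,\pi)$. On this interval $\vartheta_x-\vartheta_y$ has the sign of $\mathsf h_x-\mathsf h_y$. As $g_{0,1}>0$, we get $\mathsf h_x<\mathsf h_y$.

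By Appendix~\ref{app-R}, $(-\mathsf h_x,\mathsf h_y,-\mathsf h_z)$ is thus a positive multiple of the couplings \eqref{J} for some $0<x'<1$ and $|y'|<1$. The angles of Baxter's matrix with parameters $x'$ and $q'=-x'y'$ satisfy the system \eqref{ode} with these couplings. So they coincide with the $\vartheta_a$ after a rescaling of $\alpha$. They also satisfy \eqref{angles}, with $\gamma_s$ in place of $G_s$, and the condition on $\vartheta_z(\pi)$ shows that the rescaling is trivial.

Comparing the first Fourier coefficients in \eqref{angles}, we find
\[
\frac{x'\pm y'}{1\pm x'y'}=(u_1\pm v_1)\big|_{x',q'}=g_{0,1}\pm g_{1,1}=\frac{x\pm y}{1\pm xy}.
\]
By the addition formula for $\tanh$, this implies $x'=x$ and $y'=y$. \qed

\medskip\noindent{\it Proof of Theorem~\ref{main} (i), (ii) --- \ }
Let $X\in\A_{[1,k-2]}$ and $A=\rho(X)$. Using \eqref{exch} to move $V_a(\alpha)$ through $k$ factors $V_b$, we obtain
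\[
\rho_\alpha(X)=w\,\mathbf R\,A\,\mathbf R^*w^*,\qquad\mathbf R=R_{k,k+1}(\alpha)\cdots R_{12}(\alpha),\qquad
w=\rho^k\Big(\sum_aV_a(\alpha)V_a^*\Big).
\]
The unitary $w$ commutes with $\A_{[1,k]}$, which contains $A$ and $[H,A]$. By Proposition~\ref{prop-R} we get, in norm,
\[
\Ad\big(T(\alpha)T^{-1}\big)(A)=A+i\alpha[H,A]+O(\alpha^2).
\]
By translation this holds for every local $A$. On each $\F_n$ we have $T(\alpha)T^{-1}=1+i\alpha\E+O(\alpha^2)$. Hence $[\E,A]=[H,A]$ on the domain of $\E$. Local operators are analytic elements for the dynamics \cite{BR}, so (i) follows.

Since $\E\geq0$ and $\E\Omega=0$, $\omega$ is a ground state. By \eqref{gen}, $\Omega$ is cyclic in $\F^{\rm ev}$ and $U\Omega$ is cyclic in $\F^{\rm odd}$. The state defined by $U\Omega$ was identified after \eqref{U}. In a ground state representation, $e^{it\E}$ belongs to the weak closure of $\A$ \cite[Proposition 5.3.19]{BR}. So does the projection on $\ker\E=\mathbb C\Omega$, and $\omega$ is pure. \qed

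\section{Form factors and dynamical correlation functions}\label{sec-ff}

The $n$-kink form factor of $A\in\A$ is the function $F_n^A=(A\Omega)_n\in\F_n$. It vanishes for odd $n$.

\begin{thm}\label{thm-ff}
For $A,B\in\A$, $r\in\mathbb Z$ and $t\in\mathbb R$,
\begin{equation}\label{series}
\omega\big(A^*\,T^rB(t)T^{-r}\big)=\sum_{n\ \rm even}\int\frac{d^n\theta}{(2\pi)^n}\;\overline{F_n^A(\theta)}\,F_n^B(\theta)\prod_{j=1}^ne^{irp(\theta_j)+it\eps(\theta_j)} .
\end{equation}
The series converges absolutely, uniformly in $r$ and $t$. If $A\in\A_{(-\infty,0]}$, $B\in\A_{[1,\infty)}$, $t=0$ and $r\geq0$, the sum of the terms with at least $n$ kinks is bounded by $\|A\|\,\|B\|\,\kappa^{nr}$.

For $B\in\A_{[1,\infty)}$ and $X=\psi_{m_1}\cdots\psi_{m_n}$ with $n$ even, one has the absolutely convergent trace representation
\begin{equation}\label{trace}
\langle X\Omega,B\Omega\rangle=\frac1{\tr x^{2D}}\sum_{d\geq0}x^{2d}\,\tr_{\HH_d}(X^*B).
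\end{equation}
\end{thm}

\Proof By Theorem~\ref{main}, the left-hand side of \eqref{series} is $\langle A\Omega,T^re^{it\E}B\Omega\rangle$. This gives the expansion and its convergence.

If $A\in\A_{(-\infty,0]}$, it commutes with $\Mev$. The modular operator of $\Mev$ on $\F^{\rm ev}$ is the restriction of $\Delta$, so $\|\Delta^{-1/4}A\Omega\|\leq\|A\|$. By \eqref{half},
\[
\langle A\Omega,T^rB\Omega\rangle=\langle\Delta^{-1/4}A\Omega,\,T_{1/2}^r\,\Delta^{1/4}B\Omega\rangle .
\]
This identity holds in each $\F_n$, whence the bound.

Let $P_d\in\Mev$ be the projection on $\HH_d$, and $J$ the modular conjugation. As $P_d$ has degree zero, $P_d\Omega=P_d'\Omega$ with $P_d'=JP_dJ\in\M'$. Thus
\[
\langle X\Omega,B\Omega\rangle=\sum_d\langle P_d'X\Omega,P_d'B\Omega\rangle=\sum_d\omega\big((XP_d)^*BP_d\big),
\]
and Proposition~\ref{prop-H}~(iii) gives \eqref{trace}. \qed

\begin{rem}
The left-hand side of \eqref{trace} is $\sqrt{n!}$ times the Fourier coefficient of $F_n^B$ of index $(m_1,\dots,m_n)$, plus known linear functionals of the $F_k^B$ with $k<n$. So \eqref{trace} determines all form factors recursively. Local operators are polynomials in $V_\pm$ and $V_\pm^*$. The matrix elements of $\psi_m$ and $V$ follow from \eqref{no} and \eqref{Wrel} by finite recursions, and $V$ is normalized by $\|V\ket0\|=1$.
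\end{rem}

\begin{rem}
The functions $\omega(\sigma_0^a\sigma_r^a(t))$ are invariant under $\Theta$. By Theorem~\ref{main}~(iii), they are the thermodynamic limits of the zero-temperature correlation functions of the periodic chain.
\end{rem}

The normalization of the two-kink form factor of $\sigma^z$ involves $\mathsf m=\omega(\sigma_1^z)$. Its value was predicted by Baxter and Kelland \cite{BK}, and the argument of \cite{JMN} applies directly in our setting.

\begin{lemma}\label{lem-m}
$\displaystyle\mathsf m=\prod_{n\geq1}\left(\frac{1-x^{2n}}{1+x^{2n}}\cdot\frac{1+(xy)^{2n}}{1-(xy)^{2n}}\right)^2>0$.
\end{lemma}

\Proof The function $\mathcal G(\zeta)=\tr\big((x/\zeta)^DV(x\zeta)^DV\big)=\mathcal G(1/\zeta)$ is holomorphic for $x<|\zeta|<1/x$ and continuous on the closed annulus. From $x^DV=V^*x^D$ and \eqref{spins}, we get $\mathsf m=\mathcal G(-1)/\mathcal G(1)$.

The trace of \eqref{exch2} against $x^{2D}$ gives $\mathcal G(\zeta/x)=\mathcal G(x\zeta)\,G_0(\zeta)/G_0(1/\zeta)$ for $|\zeta|=1$. The function $\exp\sum_mg_{0,m}(\zeta^m+\zeta^{-m})/(x^{-m}-x^m)$ satisfies the same equation. The ratio of the two solutions is an elliptic function without poles, hence a constant. For odd $m$, \eqref{angles} and Proposition~\ref{prop-R} give $g_{0,m}=u_m/m$ at $q=-xy$. So
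\[
\log\mathsf m=-4\sum_{m\ \rm odd}\frac1m\Big(\frac{x^{2m}}{1-x^{2m}}-\frac{(xy)^{2m}}{1-(xy)^{2m}}\Big),
\]
which is the claim. \qed

\medskip
Write $\log\gamma_0(w)=\sum_mc_mw^m$, at $q=y$, and set
\begin{equation}
f(\theta)=\exp\sum_{m\geq1}c_m\,\frac{1-\cos m(\theta-i\lambda)}{\sinh m\lambda}.
\end{equation}
Since $c_m=O(x^m)$, this function is holomorphic and non-zero for $-\lambda<\Im\theta<3\lambda$. It satisfies $f(\theta)=r_0(\theta)f(-\theta)$, $f(\theta+2i\lambda)=f(-\theta)$ and $f(i\lambda)=1$.

\begin{thm}\label{thm-2}
The two-kink form factor of $\sigma_1^z$ is
\begin{equation}\label{F2}
F(\theta_1,\theta_2)=\frac{\mathsf m}{\sqrt2}\,f(\theta_2-\theta_1)\,\frac{\eps(\theta_1)-\eps(\theta_2)}{1-e^{-ip(\theta_1)-ip(\theta_2)}} .
\end{equation}
\end{thm}

\Proof Let $g=(1+x\xi^{-2})e_k$, so that $g/\tau\in\mathcal O$. The operator $\sigma_1^z$ commutes with $\tilde\psi[g]=\sum g_m\tilde\psi_m$. By \eqref{U} it anticommutes with $\psi[g]=T\psi[g/\tau]T^{-1}$. Since $\psi[g]\Omega=\tilde\psi[g]\Omega$, we get $(\tilde\psi[g]+\psi[g])\sigma_1^z\Omega=0$. The one-kink component of this identity is
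\begin{equation}\label{weak}
\sqrt2\int\frac{d\beta}{2\pi}\,\big[g(\beta-i\lambda)F(\theta,\beta)+g(\beta+i\lambda)F(\beta,\theta)\big]=-2\mathsf m\,g(\theta).
\end{equation}

Fix $\theta$ outside a null set. The equations \eqref{weak}, $k\in\mathbb Z$, are relations between Fourier coefficients in $\beta$. They mean that there is a meromorphic function $\Phi$ on $|\Im\beta|<\lambda$ with $L^2$ boundary values
\[
\Phi(\beta-i\lambda)=\sqrt2F(\theta,\beta),\qquad\Phi(\beta+i\lambda)=-\sqrt2F(\beta,\theta).
\]
It has a simple pole of residue $2i\mathsf m$ at $\beta=\theta$, at most simple poles at $\beta=\pm\pi/2+i\lambda/2$, and no other pole. Indeed, the residue theorem shows that any such function solves \eqref{weak}. After subtracting one of them and multiplying by $1+x\xi^{-2}$, the homogeneous equations are those which characterize boundary values of holomorphic functions.

Since $\sigma_1^z$ commutes with $(-1)^\K$, $F$ is invariant under the joint shift by $\pi$. So \eqref{S2} gives $F(\theta,\beta)=-r_0(\beta-\theta)F(\beta,\theta)$. Consequently $Q(\theta,\beta)=\sqrt2F(\theta,\beta)/f(\beta-\theta)$ is antisymmetric, and extends to an elliptic function of $\beta$ with periods $2\pi$ and $2i\lambda$. It has a simple pole of residue $2i\mathsf m$ at $\theta+i\lambda$, and otherwise at most simple poles at the two poles of $\tau$.

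The function
\[
Q_0(\theta,\beta)=\mathsf m\,\frac{\eps(\theta)-\eps(\beta)}{1-\tau(\theta)^{-1}\tau(\beta)^{-1}}
\]
has the same properties. To see this, note that $\eps=-i\tau'/\tau$ is even and that $\eps(\theta+i\lambda)=-\eps(\theta)$. The denominator vanishes only at $\beta=\theta+i\lambda$ and at $\beta=-\theta$, and the second zero is cancelled by the numerator.

Thus $Q-Q_0$ is a combination of $1$ and $\tau(\beta)$, with coefficients depending on $\theta$. By antisymmetry it is a constant multiple of $\tau(\beta)-\tau(\theta)$. This function is odd under the joint shift by $\pi$, so the constant is zero. \qed

\medskip
This form factor was first studied by free field methods in \cite{Las}. Theorems~\ref{thm-ff} and~\ref{thm-2} determine the longitudinal dynamical structure factor exactly at all energies $0<E<4\min\eps$. In this range it is the image of the measure $|F|^2d^2\theta/(2\pi)^2$ under the map
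\[
(\theta_1,\theta_2)\mapsto\big(p(\theta_1)+p(\theta_2),\ \eps(\theta_1)+\eps(\theta_2)\big).
\]

\section{Long-distance behavior of the two-point function}\label{sec-as}

\begin{cor}\label{cor-as}
As $r\to+\infty$,
\begin{equation}\label{asy}
\omega(\sigma_0^z\sigma_r^z)=\mathsf m^2+\frac{\mathsf m^2\kappa^{2r+2}}{\pi r^2}\left[\frac{f(0)^2}{(1-\kappa^2)^2}-(-1)^r\frac{f(\pi)^2}{(1+\kappa^2)^2}+O\Big(\frac1r\Big)\right].
\end{equation}
For the antiferromagnetic chain in its original variables, the right-hand side is multiplied by $(-1)^r$.
\end{cor}

\Proof By Theorem~\ref{thm-ff}, the terms with four or more kinks contribute $O(\kappa^{4r})$. With $w=\tau(\theta_1)\tau(\theta_2)$, the two-kink term is
\[
-\frac{\mathsf m^2}2\int\frac{d^2\theta}{(2\pi)^2}\,f(\theta_1-\theta_2)f(\theta_2-\theta_1)\,\big(\eps(\theta_1)-\eps(\theta_2)\big)^2\frac{w^{r+1}}{(1-w)^2}.
\]
We shift both rapidities by $i\lambda/2$. No pole is crossed, because $|w|<1$ inside the strip and the poles of $\eps$ are cancelled by $w^{r+1}$.

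On the new contour, $|w|$ is maximal at the four points where $\Re\theta_1,\Re\theta_2\in\{0,\pi\}$. Let $s_j$ be the deviations from such a point. Then $\log|\tau(\theta_j)|=\log\kappa-\mathsf a s_j^2/2+O(s_j^4)$ with $\mathsf a>0$, and $\eps(\theta_j)=i\mathsf a s_j+O(s_j^3)$. We have
\[
\int\mathsf a^2(s_1-s_2)^2e^{-r\mathsf a(s_1^2+s_2^2)/2}\,d^2s=\frac{4\pi}{r^2}.
\]
By Laplace's method, each point contributes $\mathsf m^2f^2w^{r+1}/\big(2\pi r^2(1-w)^2\big)$, up to a factor $1+O(1/r)$. Two of the points have $w=\kappa^2$ and $f=f(0)$, and the other two have $w=-\kappa^2$ and $f=f(\pi)$. \qed

\medskip
The decay rate $\kappa^2$ is the one predicted in \cite{JKM}. It depends only on $x$, whereas the amplitudes depend on both $x$ and $y$. For the XXZ chain, the long-distance behavior was studied through form factors in \cite{DGKS}.

\section{Conclusion}

We have diagonalized the infinite antiferromagnetic XYZ chain in its vacuum and kink sectors, and proved the form factor expansion of its dynamical correlation functions. By rotations of the spins, the results cover all couplings with $J_xJ_yJ_z>0$ for which one $|J_a|$ is strictly larger than the other two.

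Two limitations remain. First, we have a closed formula only for the two-kink form factor of $\sigma^z$. The other form factors are given by the convergent traces \eqref{trace}, and we have not compared these with the multiple integrals of \cite{Las}. Second, the regime $J_xJ_yJ_z<0$, that is $|y|>x$, is not covered. There the $S$-matrix has poles in the physical strip, and the Fock space has to include the bound states of \cite{JKM}.

\appendix

\section{Properties of Baxter's $R$-matrix}\label{app-R}

Let $0<x<1$ and $|q|<x$. The functions \eqref{gamma} are the infinite products
\[
\gamma_0(w)=\frac{(q^2w/x;q^2)}{(xw;q^2)}\,\chi(w^2),\qquad\gamma_1(w)=\frac{(qw/x;q^2)}{(qxw;q^2)}\,\chi(w^2),
\]
\[
\chi(z)=\prod_{n\geq0}\frac{(x^{4n+2}z;q^2)\,(q^2x^{4n+2}z;q^2)}{(x^{4n+4}z;q^2)\,(q^2x^{4n}z;q^2)} .
\]
They are holomorphic for $|w|<\min(x^{-2},|q|^{-1})$, the pole of the first factor of $\gamma_0$ at $1/x$ being cancelled by $\chi$. They have no zero for $|w|\leq1$. Hence $\Rc(\theta;q)$ is holomorphic near the strip $0\leq\Im\theta\leq\lambda$. For real $\theta$ it is unitary, with $\Rc(0)=1$ and $\Rc(-\theta)=\Rc(\theta)^{-1}$.

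The weights \eqref{R} are Baxter's weights divided by the partition function per site; see \cite[Chapter 10]{Bax}, \cite{JMN,FIJKMY1}. Explicitly,
\[
a:b:c:d=\snh(\Lambda-u):\snh u:\snh\Lambda:k\snh\Lambda\snh u\snh(\Lambda-u).
\]
Here $\snh u=-i\operatorname{sn}(iu)$, the modulus $|k|$ has nome $q^2$ and real quarter period $I$, the sign of $k$ is that of $-q$, and $\Lambda=2I\lambda/\pi$, $u=-2iI\theta/\pi$. The matrix \eqref{R} is the usual braid form of the $R$-matrix, conjugated by $1\otimes\sigma^x$. We use from these references the Yang--Baxter equation
\begin{equation}\label{ybe}
\Rc_{12}(\beta)\Rc_{23}(\alpha+\beta)\Rc_{12}(\alpha)=\Rc_{23}(\alpha)\Rc_{12}(\alpha+\beta)\Rc_{23}(\beta),
\end{equation}
and the crossing symmetry: under $\theta\to i\lambda-\theta$, the normalized weights $a$ and $b$ are exchanged, while $c$ and $d$ are invariant. In components,
\begin{equation}\label{cross}
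\Rc^{\,jl}_{ik}(i\lambda-\theta)=\Rc^{\,ij}_{kl}(\theta).
\end{equation}

Writing $r_s=e^{i\phi_s}$, we have
\begin{equation}\label{phi}
\phi_0'=\sum_{m\geq1}(4k_m\cos2m\theta-2u_m\cos m\theta),\qquad\phi_1'=1+\sum_{m\geq1}(4k_m\cos2m\theta-2v_m\cos m\theta).
\end{equation}
The eigenvalues of $-i\Rc'(0)$ are $\phi_s'(0)$ and $\phi_s'(\pi)$. So this matrix is, up to a constant, the density \eqref{H} with
\[
J_x=\sum_{m\ \rm odd}(u_m+v_m),\qquad J_y=\sum_{m\ \rm odd}(u_m-v_m),\qquad J_z=\frac12+\sum_{m\ \rm even}(u_m-v_m).
\]
For $q=-xy$ with $|y|<1$, this is \eqref{J}.

With $\varsigma=\snh\Lambda\in(0,\infty)$, the elliptic form of the weights gives
\[
J_x:J_y:J_z=(1+k\varsigma^2):(1-k\varsigma^2):\sqrt{(1+\varsigma^2)(1+k^2\varsigma^2)} .
\]
These relations are inverted by $\big(\frac{1-k}{1+k}\big)^2=\frac{J_z^2-J_x^2}{J_z^2-J_y^2}$ and $k\varsigma^2=\frac{J_x-J_y}{J_x+J_y}$, with $1+\varsigma^2=J_z^2/J_x^2$ if $k=0$. Thus every triple with $J_z>|J_x|,|J_y|$ and $J_x+J_y>0$ is a positive multiple of \eqref{J} for some $0<x<1$ and $|y|<1$. By \eqref{J}, both $J_x$ and $J_y$ are positive exactly when $|y|<x$.

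\section{Proof of the exclusion estimate}\label{app-ex}

We prove Proposition~\ref{prop-ex}. As a function of one rapidity, an $n$-kink wave function has $2(n-1)$ zeros on the real axis. We show that the $S$-matrix does not grow fast enough to compensate for them.

\paragraph{Growth of the $S$-matrix.} Let $|y|=e^{-\mu}$, so that $\lambda<\mu\leq\infty$. By \eqref{phi}, $\phi_0'=\mathsf K-\mathsf B$ and $\phi_1'=\mathsf K+\mathsf A$, where $\mathsf K$ is $\pi$-periodic and the Fourier coefficients are
\[
\hat{\mathsf K}_{2m}=\frac{\sinh m(\mu-\lambda)}{\sinh m\mu\,\cosh m\lambda},\qquad
\hat{\mathsf A}_m=(\operatorname{sgn}y)^m\frac{\sinh m\lambda}{\sinh m\mu},\qquad
\hat{\mathsf B}_m=\frac{\sinh m(\mu-\lambda)}{\sinh m\mu}.
\]
These are defined by continuity at $m=0$ and at $\mu=\infty$. The functions $1/\cosh t$ and $\sinh at/\sinh bt$, $0<a<b$, have positive Fourier transforms. So $\mathsf K,\mathsf A,\mathsf B\geq0$ by Poisson summation.

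For small $\eta>0$, set $\mathsf k(\theta)=\mathsf K(\theta)+\mathsf A(\theta)+\mathsf A(\theta+\pi)+\eta$. This function is positive, even and $\pi$-periodic, and
\begin{equation}\label{k0}
|\hat{\mathsf k}_m|\leq\hat{\mathsf k}_0=1+\lambda/\mu+\eta<2 .
\end{equation}
It is strictly larger than $\phi_s'(\theta)$ and $\phi_s'(\theta+\pi)$. The matrix $\Rc$ has a constant orthonormal eigenbasis. Hence, for some $0<\delta<\lambda/4$, it is holomorphic for $|\Im\theta|\leq2\delta$ and
\begin{equation}\label{growth}
\|\Rc(\theta-i\delta)\|\leq e^{\delta\mathsf k(\theta)},\qquad\theta\in\mathbb R .
\end{equation}

\paragraph{Analyticity.} Let $A\in\M$ have degree $d$ and norm at most $1$, and let $F_n=(A\Omega)_n$. Below, $C$ denotes constants independent of $A$ and $n$. By Lemma~\ref{lem-mod}, $A\Omega=A'\Omega$ with $A'=x^{-d}JA^*J\in\M'$. Thus $\|\psi_{-m}A\Omega\|=\|A'\psi_{-m}\Omega\|\leq C$. For $m>0$, the $(n-1)$-kink component of this vector gives
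\[
\|Z_mF_n\|\leq x^m\big(C+\|Z^\dagger_{-m}F_{n-2}\|\big)\leq Cx^m\sqrt n .
\]
So the $m$-th Fourier coefficient of $F_n$ in $\theta_1$ has norm at most $Cx^m$. Similarly, $\|\tilde\psi_mA\Omega\|\leq1$ shows that the $(-m)$-th coefficient in $\theta_n$ has norm at most $Cx^m$.

Therefore $F_n$ extends holomorphically to $-\lambda/2\leq\Im\theta_1\leq0$, and also to $0\leq\Im\theta_n\leq\lambda/2$, with $L^2$ norms at most $C$. With $\theta'=(\theta_2,\dots,\theta_n)$, the exchange symmetry gives
\begin{equation}\label{move}
\bF_n(\theta,\theta')=(-1)^{n-1}\Rc_{12}(\theta_2-\theta)\cdots\Rc_{n-1,n}(\theta_n-\theta)\,\bF_n(\theta',\theta).
\end{equation}
This continues $\bF_n$ in its first variable to $|\Im\theta|\leq2\delta$. All derivatives in $\theta_1$ are thus bounded in $L^2$ by constants depending on $n$ and $d$. By the exchange symmetry the same holds for each variable. So $F_n$ is smooth and lies in a fixed compact set.

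For real arguments, $\|\bF_n\|$ is symmetric and $\pi$-periodic in each variable. Since $\Rc(0)=1$, \eqref{S} shows that $\bF_n(\theta,\theta')$ vanishes at $\theta=\theta_j$ and at $\theta=\theta_j+\pi$, for $j=2,\dots,n$.

\paragraph{Potential estimate.} On the cylinder $|\Im\theta|\leq\delta$, let $u$ be harmonic except for singularities $\log|\theta-\theta_0|$ at $\theta_0=0,\pi$. We prescribe the boundary values $\delta\mathsf k(\Re\theta)$ for $\Im\theta=\delta$ and $0$ for $\Im\theta=-\delta$. For almost every $\theta'$, the function
\[
\|\bF_n(\theta,\theta')\|^2\exp\Big(-2\sum_{j\geq2}u(\theta-\theta_j)\Big)
\]
is subharmonic, because the zeros of $\bF_n$ remove the singularities. By \eqref{growth} and \eqref{move}, its boundary values are at most $\|\bF_n(\theta',\theta)\|^2$ on the upper side and $\|\bF_n(\theta,\theta')\|^2$ on the lower side. The Poisson integral then gives, for real arguments,
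\begin{equation}\label{pois}
\|\bF_n(\theta_1,\theta')\|^2\leq\mathsf W(\theta')\exp\Big(2\sum_{j\geq2}u(\theta_1-\theta_j)\Big),\qquad\int\mathsf W(\theta')\frac{d^{n-1}\theta'}{(2\pi)^{n-1}}\leq C .
\end{equation}

Let $\mathsf g$ be the Green function of the cylinder. For real $\theta$ and $0\leq t<\delta$,
\[
\mathsf g(\theta+it)=-\sum_{l\in\mathbb Z}\log\Big|\tanh\frac{\pi(\theta+it+2\pi l)}{4\delta}\Big|=\sum_{m\in\mathbb Z}\frac{\sinh m(\delta-t)}{2m\cosh m\delta}\,e^{im\theta}.
\]
The first expression shows that it decreases with $t$. On the real axis,
\[
u(\theta)=\sum_m\frac{\delta\,\hat{\mathsf k}_me^{im\theta}}{2\cosh m\delta}-\mathsf g(\theta)-\mathsf g(\theta+\pi).
\]
By \eqref{k0} we can choose $t>0$ with $\delta-t>\delta\hat{\mathsf k}_0/2$. Then $u\leq\tilde u$ on the real axis, where
\[
\tilde u(\theta)=\sum_{m\ \rm even}\Big(\frac{\delta\,\hat{\mathsf k}_m}2-\frac{\sinh m(\delta-t)}m\Big)\frac{e^{im\theta}}{\cosh m\delta}.
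\]
The function $\tilde u$ is continuous, its Fourier coefficients are non-positive, and its mean $-\nu'$ is negative and independent of $d$. Hence
\[
\sum_{i\neq j}u(\theta_i-\theta_j)\leq-\nu'n^2+Cn .
\]
Every configuration thus has an index $i$ with $\sum_{j\neq i}u(\theta_i-\theta_j)\leq-\nu'n+C$. We apply \eqref{pois} with $\theta_i$ as first variable and integrate. This gives $\|F_n\|^2\leq Cn\,e^{-2\nu'n}$. \qed

\section{Translation invariant ground states}\label{app-gs}

We prove Theorem~\ref{main}~(iii). The idea is that states with a bounded number of kinks look like the vacuum at most sites. Let $P_n$ and $P_{\leq n}$ be the spectral projections of $N$. Let $A$ be a local operator with $\Theta(A)=A$ and $\omega(A)=0$. Set $A_j=T^jAT^{-j}$, and $A_I=\sum_{j\in I}A_j$ for an interval $I$.

\begin{lemma}\label{lem-dil}
For fixed $n\leq n_0$, $\ \beta_n(\ell)=\sup_{|I|\leq\ell}\|P_{\leq n_0}A_IP_n\|=o(\ell)$ as $\ell\to\infty$.
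\end{lemma}

\Proof For $n=0$ this is the mean ergodic theorem, since $\Omega$ is the only $T$-invariant vector. We proceed by induction on $n$. Below, $(c_i)_{i\in\mathbb Z}$ denotes a rapidly decreasing sequence depending on $A$ and $n_0$.

As $p$ is a diffeomorphism of the circle, the functions $b_i=\tau^i\sqrt\eps$ form an orthonormal basis of $\mathfrak h$. We claim that, between vectors with at most $n_0$ kinks,
\begin{equation}\label{comm}
\|[A_j,Z^\dagger(b_i)]\|\leq c_{i-j}\quad(i>j),\qquad\|[A_j,\tilde Z^\dagger(b_i)]\|\leq c_{i-j}\quad(i\leq j).
\end{equation}
Choose a Schwartz function $g$ such that $\int g(t)e^{itE}dt$ equals $1$ on the range of $\eps$ and $0$ on the range of $-\eps$. Then
\[
Z^\dagger(\tau^k)=\int g(t)\,e^{it\E}\,T^k\psi_0T^{-k}\,e^{-it\E}\,dt .
\]
By \eqref{U}, $T^k\psi_0T^{-k}$ commutes with the $\Theta$-invariant operators supported on sites $\leq k$. By the Lieb--Robinson bound \cite{BR}, $A_j(-t)$ lies within $Ce^{v|t|-(k-j)}$ of such an operator. So $[A_j,Z^\dagger(\tau^k)]$ decreases rapidly as $k-j\to+\infty$. Expanding the smooth function $\sqrt\eps$ in powers of $\tau$ gives the first bound. The second one follows in the same way, since $T^k\tilde\psi_0T^{-k}$ commutes with $\A_{[k+1,\infty)}$.

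Let $\Psi\in\F_n$ be a unit vector, and write $\Psi=\sum_ib_i\otimes\Psi_i=\sum_i\tilde\Psi_i\otimes b_i$ with $\Psi_i,\tilde\Psi_i\in\F_{n-1}$. Let $Q_j$ (resp.\ $\tilde Q_j$) project the first (resp.\ last) factor of $\mathfrak h^{\otimes n}$ on the span of the $b_i$ with $i\leq j$. Let $\Sx=\Sx_{n-1}\cdots\Sx_1$. Since $\Sx\Psi=\Psi$ and $\Pi_n\Sx=\Pi_n$, we have for every $j$
\begin{equation}\label{split}
\Psi=\frac1{\sqrt n}\Big(\sum_{i>j}Z^\dagger(b_i)\Psi_i+\sum_{i\leq j}\tilde Z^\dagger(b_i)\tilde\Psi_i\Big)+\Pi_n(\Sx Q_j-\tilde Q_j\Sx)\Psi .
\end{equation}
The operator $\Sx$ moves the first variable to the last position and multiplies by a smooth matrix. Its blocks $\bra{b_{i'}}_n\Sx\ket{b_i}_1$ are therefore Fourier coefficients of a smooth function of $p$, and have norm at most $c_{i-i'}$. So the last term of \eqref{split} has norm at most $\sum_ic_{i-j}\|\Psi_i\|$. Summed over $j\in I$, this is $O(\sqrt\ell)$. The same estimate holds for the commutator terms controlled by \eqref{comm}.

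Hence, for a unit vector $\Xi$ with at most $n_0$ kinks,
\[
\langle\Xi,A_I\Psi\rangle=\frac1{\sqrt n}\sum_i\Big(\langle Z(b_i)\Xi,A_{I\cap(-\infty,i)}\Psi_i\rangle+\langle\tilde Z(b_i)\Xi,A_{I\cap[i,\infty)}\tilde\Psi_i\rangle\Big)+O(\sqrt\ell).
\]
We have $\sum_i\|Z(b_i)\Xi\|^2\leq n_0$, and likewise for $\tilde Z$. So $\beta_n\leq2\sqrt{n_0}\,\beta_{n-1}+O(\sqrt\ell)$. \qed

\medskip
Let $\omega'$ be a translation invariant ground state. Such states are exactly the translation invariant states of minimal energy per site \cite{BR}, so $\omega'(h_0)=\omega(h_0)$. Let $\omega_\ell$ be the product of the restriction of $\omega'$ to $I=[1,\ell]$ and the restriction of $\omega$ to the other sites. Then $\omega_\ell=\sum_i\omega(K_i^*\cdot K_i)$ for finitely many $K_i\in\A_I$ with $\sum_iK_i^*K_i=1$. It is a normal state on $\F^{\rm ev}$, with energy
\[
\sum_i\langle K_i\Omega,\E K_i\Omega\rangle=\sum_i\omega(K_i^*[H,K_i])=\sum_{j=0}^\ell\big(\omega_\ell(h_j)-\omega(h_j)\big)\leq4\|h_0\|.
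\]
Since $\E\geq N\min\eps$, the probability of $N>n_0$ in $\omega_\ell$ is at most $C/n_0$, uniformly in $\ell$. Lemma~\ref{lem-dil} then gives
\[
|\omega'(A)|=\lim_{\ell\to\infty}\frac{|\omega_\ell(A_I)|}\ell\leq\frac{C\|A\|}{\sqrt{n_0}}
\]
for every $n_0$. So $\omega'(A)=0$.

We have shown that $\omega'$ and $\omega$ agree on all $\Theta$-invariant operators, that is,
\[
\omega'+\omega'\circ\Theta=\omega+\omega\circ\Theta .
\]
The states $\omega$ and $\omega\circ\Theta$ are pure, translation invariant, and distinct by Lemma~\ref{lem-m}. The translation invariant states form a simplex \cite{BR}, so $\omega'$ is a mixture of these two states.

Finally, every limit point of the zero-temperature states of the periodic chains is a ground state which is invariant under translations and under $\Theta$. It is therefore equal to $\frac12(\omega+\omega\circ\Theta)$. \qed

\end{document}
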